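\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cQ}{\mathscr{Q}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\del}{\partial}
\newcommand{\si}{\sigma}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\tr}{tr}
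\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Sk}{Sk}

\begin{document}
\title[Skein algebra and stable vector bundles]{Skein algebra, quantum monodromy and stable vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Takhtajan proved that the Riemann--Hilbert correspondence takes the Goldman form to the Liouville form on the space of flat connections over the moduli space $\cN$ of stable bundles of rank $n$ and degree $0$. We show that this identity is the first-order term of an exact isomorphism between the quantizations of the two forms. The $\mathrm{GL}(n)$ skein algebra of a surface of genus $g>1$, with $q=e^{\pi\ii\hbar}$, is the algebra of all global twisted differential operators of exponential type on $\cN$, unless $(g,n)=(2,2)$, when this is false. No completion is involved: all series in $\hbar$ converge, and every such operator is a finite linear combination of links.
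\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A flat bundle on a compact Riemann surface $X$ of genus $g>1$ can be given by its monodromy or by a holomorphic differential equation, and each description has its own symplectic form. On the $\mathrm{GL}(n,\CC)$-character variety $\cK$ it is the Goldman form $\omega_G$. The connections in stable bundles of rank $n$ and degree $0$ form an affine bundle $\cA$ over the moduli space $\cN$, and the quasi-unitary sections of $\cA$ transfer to it the Liouville form $\omega_L$ of $T^*\cN$. The main theorem of Takhtajan \cite{Ta} says that the monodromy map $\cQ:\cA\to\cK$ satisfies
\begin{equation}\label{classical}
\cQ^*\omega_G=-2\ii\,\omega_L .
\end{equation}
Related formulas in Tyurin parameters are in \cite{Kr,BNR}, and a version for line bundles with connection is developed in \cite{EFW}.

Both sides of \eqref{classical} have a standard quantization. For the Goldman form it is Turaev's skein algebra $\Sk_n(X)$ of links in $X\times[0,1]$, which depends on a parameter $q$ (see \cite{Tu,AMR}). For the Liouville form one replaces the momenta $p$ by $\hbar\,\del/\del x$ and gets twisted differential operators on $\cN$. Monodromy grows exponentially in $p$, so operators of infinite order are needed. Let $\cD$ be the sheaf of twisted operators whose symbols $f(x,p,\hbar)$ are holomorphic for small $\hbar$ and satisfy $|f|\le Ce^{c|p|}$, locally in $x$. We take the skein algebra over the field $\KK$ of convergent Laurent series in $\hbar$.

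\begin{theorem*}
Let $q=e^{\pi\ii\hbar}$. Every framed oriented link $L$ determines an operator $W_L\in\Gamma(\cN,\cD)$, whose symbol at $\hbar=0$ is the product of the traces of monodromy along the components of $L$. The map
\[
W:\Sk_n(X)\longrightarrow\Gamma(\cN,\cD)[\hbar^{-1}]
\]
is a homomorphism of $\KK$-algebras. It is an isomorphism if and only if $(g,n)\neq(2,2)$.
\end{theorem*}

Formula \eqref{classical} is the multiplicativity of $W$ modulo $\hbar^2$. The main point of the theorem is finiteness: a growth condition, local on $\cN$, forces an operator to be a \emph{finite} combination of links. This cannot be seen order by order in $\hbar$. For instance, the substitution $y\mapsto y+\hbar y^2$ is invertible to all orders, but it is not an automorphism of $\KK[y]$. Finiteness comes from three other sources: the asymptotics of large twist deformations, a study of degenerate representations of the surface group, and a Bernstein inequality for skein categories.

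The operators $W_L$ are a version of Verlinde's loop operators \cite{Ve}. Their relation with trace functions and skein algebras is known in conformal field theory at the physical level of rigor; the closest works are those of Frenkel, Gukov and Teschner \cite{FGT} and of Gaiotto and Teschner \cite{GT}. Xu \cite{Xu} quantizes a Riemann--Hilbert--Birkhoff map by means of quantum Stokes matrices. To construct $W_L$ we use the Knizhnik--Zamolodchikov--Bernard (KZB) connection \cite{Be}, in the form given by Felder \cite{Fe}, and the scheme of the Kontsevich integral \cite{BN}. Holonomicity of skein modules was exploited in \cite{GJS,JR}. Our Bernstein inequality combines Joseph's argument for the Weyl algebra with the encircling trick of quantum topology. The analysis of large twists is guided by the theory of harmonic maps to trees and buildings \cite{Wo,KNPS}.

The paper is organized as follows. In \S\,\ref{liouville} we define the sheaf $\cD$. In \S\,\ref{goldman} we recall the skein category, prove the Bernstein inequality (Proposition \ref{bernstein}) and study degenerate representations (Proposition \ref{boundary}). In \S\,\ref{monodromy} we construct $W$. In \S\,\ref{twists} we show that a global operator has finitely many weights with respect to the twist along a simple curve (Proposition \ref{finite}). In \S\,\ref{final} we combine these results to prove Theorem \ref{main}, and recover \eqref{classical}.

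Throughout, $G=\mathrm{GL}(n,\CC)$, $\fg=\End\CC^n$, $\oo=\CC\{\hbar\}$, $\KK=\oo[\hbar^{-1}]$ and $q=e^{\pi\ii\hbar}$.

\section{Quantization of the Liouville form}\label{liouville}
\subsection{Quasi-unitary charts}
Let $E$ be a stable bundle with its flat unitary connection $\nabla_E$, and let $\mu_1,\dots,\mu_d$ be a basis of harmonic $\End E$-valued $(0,1)$-forms. The connections $\nabla_x=\nabla_E+\sum x_a\mu_a$ are flat, and $\nabla_x\mu_a=0$. For $x$ in a small polydisc $U$ their $(0,1)$-parts define stable bundles $E_x$. This gives a chart on $\cN$, and $x\mapsto\nabla_x$ is a quasi-unitary section in the sense of \cite{Ta}. Let $\theta^a$ be the Higgs fields on $E_x$ with $\int_X\tr\theta^a\wedge\mu_b=2\pi\ii\,\delta^a_b$. Then $(x,p)\mapsto\nabla_x+\sum p_a\theta^a$ gives coordinates on $\cA$, and in the normalization of \cite{Ta}
\begin{equation}\label{darboux}
-2\ii\,\omega_L=2\pi\ii\sum dp_a\wedge dx_a .
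\end{equation}

Let $e_\alpha$, $e^\alpha$ be bases of $\fg$, dual for the trace form, and let $\xi^\circ$ be the traceless part of $\xi\in\fg$. In the enveloping algebra,
\begin{equation}\label{casimir}
\sum[\xi,e^\alpha]\,e_\alpha=n\xi^\circ .
\end{equation}
We put $k\xi=\hbar^{-1}\xi-n\xi^\circ$ and $\kappa(\xi,\eta)=\tr(\xi\,k\eta)$.

\subsection{Currents}
We use local coordinates on $X$ and local holomorphic frames of the family $E_x$, in which $\nabla_x=d+A(w)dw$. A \emph{lift} is an operator on this family of the local form $v+f(x,w)$, where $v$ is a vector field on $U$ and $f$ is $\fg$-valued and meromorphic in $w\in X$. Under the smooth identification $E_x=E$, a lift is $v+f$ with $\nabla_x^{0,1}f=\sum v_a\mu_a$ away from the poles. Hence a lift without poles is a scalar function of $x$. By Serre duality, for $\xi\in\fg$ and $u\in X$ there is a lift with a single pole,
\[
D_\xi(u)=\sum_a\tr(\xi\theta^a(u))\,\del_a+r_\xi(u,w),\qquad r_\xi(u,w)=\frac{\xi}{w-u}+O(1).
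\]
Locally it can be chosen linear in $\xi$ and holomorphic in $(x,u)$.

A \emph{configuration} $\bz$ is a finite set of points $z_j\in X$, with nonzero tangent vectors $t_j$ and with signs whose sum is zero. Let $V_\bz$ be the tensor product of the fibers of $E_x$ at the positive points and of the dual fibers at the negative ones. We write $\xi^{(j)}$ for the action of $\xi$ on the $j$-th factor. A lift regular at $\bz$ acts on sections of $V_\bz$ by $v+\sum f(z_j)^{(j)}$, and scalar functions act by zero. Define operators on $V_\bz$ by
\[
J_\xi(u)=D_\xi(u)+\kappa(\xi,A(u)),
\]
and extend this $\mathcal{O}_U$-linearly in $\xi$.

\begin{lemma}\label{currents}
For distinct $u,v\notin\bz$,
\begin{align*}
[J_\xi(u),J_\eta(v)]={}&J_{[r_\xi(u,v),\eta]}(v)+\kappa(\eta,\del_vr_\xi(u,v))\\
&-J_{[r_\eta(v,u),\xi]}(u)-\kappa(\xi,\del_ur_\eta(v,u)).
\end{align*}
\end{lemma}
\begin{proof}
The identity with $\kappa$ replaced by $0$ holds, because both sides are lifts with the same polar parts. Put $\alpha_1=[D_\xi(u),\nabla_x]$ and $\alpha_2=[D_\eta(v),\nabla_x]$. The remaining terms amount to the equality $\kappa(\eta,\alpha_1(v))=\kappa(\xi,\alpha_2(u))$.

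Write the two lifts in the smooth identification as $v_l+f_l$, $l=1,2$. Then $\nabla_xf_l=\nu_l-\alpha_l$, where $\nu_l$ is a linear combination of the $\mu_a$. The form $\kappa(f_2,\alpha_1)-\kappa(f_1,\nu_2)$ is closed on $X\setminus\{u,v\}$, since both terms have differential $\kappa(\nu_2\wedge\alpha_1)$. In a flat frame $f_l$ is the sum of a meromorphic and an antiholomorphic function. So the integrals of this form around $v$ and $u$ are $2\pi\ii\,\kappa(\eta,\alpha_1(v))$ and $-2\pi\ii\,\kappa(\xi,\alpha_2(u))$. Their sum is zero.
\end{proof}

On the overlap of two charts, identify the families locally and write $k(A'-A)=\sum\lambda_a\theta^a$. Subtracting the relations of Lemma \ref{currents} for $J$ and $J'$, we see that $d(\sum\lambda_adx_a)$ vanishes on the symbols of the $D_\xi(u)$, and these span the tangent space. Hence locally
\begin{equation}\label{glue}
J'=e^{-F}Je^{F},\qquad F=\hbar^{-1}F_1(x)+F_0(x),\quad dF=\sum\lambda_adx_a .
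\end{equation}
This is a form of the quasi-unitary reciprocity of \cite{Ta}.

\subsection{Operators of exponential type}\label{operators}
On $\CC^d$, let $\cD$ be the sheaf of series
\[
T=\sum_\alpha a_\alpha(x,\hbar)\frac{(\hbar\del)^\alpha}{\alpha!},\qquad |a_\alpha|\le Cc^{|\alpha|}\ \text{ for }|\hbar|<\varepsilon,
\]
with holomorphic $a_\alpha$, where $C,c,\varepsilon>0$ exist locally in $x$. Equivalently, the \emph{symbol} $f=\sum a_\alpha p^\alpha/\alpha!=\sum_j\hbar^jf_j(x,p)$ is bounded by $C'e^{c'|p|}$. We call $f_0$ the \emph{principal symbol}. If it vanishes, then $T\in\hbar\cD$ by the Schwarz lemma.

Give $\CC^d$ the maximum norm. By Cauchy's inequalities, after enlarging $C$ and $c$,
\begin{equation}\label{propagation}
|T\psi(x)|\le C\sup_{|y-x|\le c|\hbar|}|\psi(y)|
\end{equation}
for holomorphic $\psi$. Conversely, a holomorphic family of operators satisfying \eqref{propagation} for $0<|\hbar|<\varepsilon$ belongs to $\cD$: apply it to $((y-x)/\hbar)^\alpha$ and use the removable singularity theorem. For a fixed polydisc $U$ and fixed $\varepsilon$, let $\|T\|_c$ be the best constant in \eqref{propagation}, over those $(x,\hbar)$ for which the polydisc on the right lies in $U$. These are Banach norms, and
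\begin{equation}\label{norms}
\|ST\|_{c+c'}\le\|S\|_c\|T\|_{c'},\qquad \|\hbar\del_a\|_c\le 1/c .
\end{equation}

Thus $\cD$ is a sheaf of $\oo$-algebras, preserved by changes of coordinates and by the conjugations \eqref{glue}. Gluing the quasi-unitary charts in this way, we get the sheaf $\cD$ on $\cN$. In the same way we get the $\oo$-module $\bD(\bz',\bz)$ of global operators from $V_{\bz'}$ to $V_\bz$.

The symbol of a product is $\sum\hbar^{|\alpha|}\del_p^\alpha f\,\del_x^\alpha f'/\alpha!$. Under a change of chart, $p$ undergoes the affine transition map of $\cA$, and each new $f_j$ is a finite sum of derivatives of the old ones, with coefficients polynomial in $p$. This follows from the usual formula
\[
e^{-\phi/\hbar}T(e^{\phi/\hbar})=\sum_\alpha\frac{\hbar^{|\alpha|}}{\alpha!}\,\del_p^\alpha f(x,d\phi,\hbar)\;\del_y^\alpha e^{(\phi(y)-\phi(x)-d\phi(y-x))/\hbar}\Big|_{y=x},
\]
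whose $\alpha$-th term is $O(\hbar^{|\alpha|/2})$. In particular, principal symbols live on $\cA$.

\section{Quantization of the Goldman form}\label{goldman}
\subsection{The skein category}\label{skein}
Let $\bS(\bz',\bz)$ be the $\KK$-span of isotopy classes of framed oriented tangles in $X\times[0,1]$ from $\bz'$ at the bottom to $\bz$ at the top, modulo the following local relations.
\begin{itemize}
\item[(R1)] $L_+-L_-=(q-q^{-1})L_0$ for the two crossings and their smoothing.
\item[(R2)] A positive twist of the framing is the factor $q^n$, and a trivial circle is the factor $[n]=(q^n-q^{-n})/(q-q^{-1})$.
\item[(R3)] $\sum_{w\in S_{n+1}}(-q)^{-\ell(w)}T_w=0$, where $T_w$ are the positive permutation braids.
\end{itemize}
Composition is stacking, and $\Sk_n(X)=\bS(\emptyset,\emptyset)$.

We use the following standard facts \cite{RT,Br}. For a disc these relations define the category of tensor products of the vector representation of $U_q(\mathfrak{gl}_n)$ and its dual. After adding direct summands it is semisimple, with simple objects $V_\nu$ that multiply as the irreducible representations of $G$. A suitably oriented meridian, colored by a virtual representation with character $\chi$, acts on a strand colored by $V_\nu$ as the scalar
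\begin{equation}\label{meridian}
\chi(q^{2\nu_1+n-1},q^{2\nu_2+n-3},\dots,q^{2\nu_n+1-n}).
\end{equation}
The $\oo$-spans of tangles in the disc reduce modulo $\hbar$ to the spaces of $G$-morphisms. Since $\oo$ is henselian, all decompositions into simple objects are defined over $\oo$. We allow direct summands as objects of $\bS$, and use the same letters for the corresponding representations of $G$.

Put $m=2g$ and obtain $X$ from a $2m$-gon by gluing opposite sides. A neighborhood $X^\circ$ of the $1$-skeleton is a disc with $m$ oriented bands, and $X\setminus X^\circ$ is a disc. The representation variety is
\[
Y=Z\cap G^m,\qquad Z=\{\si\in\fg^m:\ \si_1\cdots\si_m=\si_m\cdots\si_1\},
\]
where $\si_i$ is the holonomy along the $i$-th band. The scheme $Y$ is an irreducible normal variety of dimension $(m-1)n^2+1$ \cite[\S11]{Si1}.

We place the objects of $\bS$ on a short segment running from the central disc of $X^\circ$ into $X\setminus X^\circ$. Every tangle is then represented by a tangle in the central disc together with parallel strands in the bands. Its \emph{length} is the number of these strands. At $\hbar=0$, a tangle from $V'$ to $V$ gives a \emph{covariant}, that is, an equivariant map $Y\to\Hom(V',V)$. By classical invariant theory, tangles of length $\le N$ give all covariants of degree $\le N$ in the entries of the $\si_i^{\pm1}$.

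Let $\Delta_i$ be the loop along the $i$-th band colored by the invertible object $\wedge^n\CC^n$, and put $\Delta=\Delta_1\cdots\Delta_m$. Stacked with vertical strands, it is an automorphism of every object.

\subsection{A Bernstein inequality}
Let $\bM$ be a bimodule over the category $\bS$, and let $T$ be an element of $\bM$. Denote by $\bM_N(V',V)$ the span of the elements $aTa'\in\bM(V',V)$, where $a$ and $a'$ have length $\le N$.

\begin{proposition}\label{bernstein}
Suppose that there are representations $Q_N$ of $G$ such that $\dim Q_N=o(N^{\dim Y})$ and
\[
\dim_\KK\bM_N(V',V)\le\dim\,(Q_N\otimes\Hom(V',V))^G
\]
for all simple $V,V'$. Then $T=0$.
\end{proposition}
\begin{proof}
Put $|\bM_N|=\sum\dim V\dim V'\dim\bM_N(V',V)$, the sum being over simple objects. Only highest weights of size $O(N)$ and with sum zero contribute. Hence
\begin{equation}\label{growth}
|\bM_N|\le\dim Q_N\sum_{V'}(\dim V')^2=\dim Q_N\cdot O(N^{n^2-1})=o(N^{mn^2}).
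\end{equation}

For a tangle $a$ over $X^\circ$, let $a\otimes1_B$ be its union with vertical strands $B$ over $X\setminus X^\circ$. Consider the symmetric polynomial
\[
\chi(y)=\prod_{l=1}^n\prod_j\,(y_l-q^{n+1-2j}),\qquad -2N<j\le0\ \text{ or }\ n<j\le n+2N .
\]
It has degree $O(N)$. For $\max|\nu_l|\le2N$, the scalar \eqref{meridian} is nonzero exactly when $\nu=0$. Normalize $\chi$ so that this scalar is $1$.

Let $e$ be an $\oo$-combination of links over $X^\circ$ of length $\le2N$. Encircling every band by a meridian colored by $\chi$ projects the strands in that band onto the trivial object. So it turns $e$ into a scalar $\langle e\rangle\in\oo$. Modulo $\hbar$, this scalar is the integral over $\mathrm{U}(n)^m$ of the function on $G^m$ defined by $e$. A meridian consists of an arc below $e$, an arc above $e$, and two vertical segments over the disc $X\setminus X^\circ$. Sliding these segments within that disc to the place of the objects, we get, for any object $B_0$,
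\begin{equation}\label{haar}
\langle e\rangle\,1_{B_0}=\sum_s b_s\,(e\otimes1_{B_s})\,c_s .
\end{equation}
Here $b_s,c_s$ do not depend on $e$ and have length $\le CN$, with $C$ independent of $N$.

For each simple $V$ choose $\oo$-combinations $a_k:\emptyset\to V$ of tangles over $X^\circ$ of length $\le N$, reducing to a basis of $(\CC[G^m]_{\le N}\otimes V)^G$. Choose $a'_l:V\to\emptyset$ in the same way. The Gram matrix $\langle a'_la_k\rangle$ is invertible, because modulo $\hbar$ it is a nondegenerate $L^2$ pairing. For simple $V,V'$, a formal combination $\sum\alpha_{kl}\,a_k\otimes a'_l$, with $a_k:\emptyset\to V$ and $a'_l:V'\to\emptyset$, defines maps
\begin{align*}
\bM_{CN}(B',B)&\to\bM_{(C+1)N}(V'\otimes B',V\otimes B),\\
S&\mapsto\sum\alpha_{kl}(a_k\otimes1_B)\,S\,(a'_l\otimes1_{B'}),
\end{align*}
one for each pair of simple $B,B'$. Count dimensions with the weight $\dim V\dim V'$ and sum over $V,V'$. The formal combinations give $(\dim\CC[G^m]_{\le N})^2\ge cN^{2mn^2}$. The families of linear maps give $|\bM_{CN}|\,|\bM_{(C+1)N}|$, which is $o(N^{2mn^2})$ by \eqref{growth}.

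So for large $N$ some nonzero combination acts as zero for all simple $B,B'$, and hence for all $B,B'$. Compose the result on the left with any $a'_i\otimes1$ and on the right with any $a_j\otimes1$, and use \eqref{haar} on both sides of $T$. We obtain
\[
\sum_{k,l}\alpha_{kl}\langle a'_ia_k\rangle\langle a'_la_j\rangle\,T=0\qquad\text{for all }i,j .
\]
At least one of these scalars is nonzero.
\end{proof}

\subsection{Degenerate representations}\label{degenerate}
If all $\si_j$ with $j\ne i$ are invertible, the equation of $Z$ reads
\[
b_i'\si_i=\si_ib_i,\qquad b_i=\si_{i+1}\cdots\si_m(\si_{i-1}\cdots\si_1)^{-1},\quad b_i'=(\si_1\cdots\si_{i-1})^{-1}\si_m\cdots\si_{i+1}.
\]
On $Y$, the matrix $b_i$ is the holonomy along the simple curve $\gamma_i$ that crosses the $i$-th band once and closes up in $X\setminus X^\circ$. Let $\bar Y$ be the closure of $Y$ in $\fg^m$.

\begin{proposition}\label{boundary}
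\textup{(i)} $\dim(Z\setminus Y)\le(m-1)n^2$.

\textup{(ii)} Let $(g,n)\ne(2,2)$. At a general point of any irreducible component $P$ of $\bar Y\setminus Y$, exactly one $\si_i$ is singular, and $b_i$ has distinct eigenvalues.
\end{proposition}
\begin{proof}
\emph{Step 1: reducible points.} We use induction on $n$. If $\si\in Z\setminus Y$ is block triangular, with blocks of sizes $a$ and $n-a$, then one diagonal block contains a singular matrix. Counting the blocks and the invariant subspace, we see that such points form a set of dimension at most $(m-1)n^2+1-(m-3)a(n-a)$. This is $\le(m-1)n^2$, with strict inequality unless $(g,n)=(2,2)$.

\emph{Step 2: irreducible points.} Fix the coranks $k_i$ of the $\si_i$, not all zero. They define a subvariety $O=\prod O_i\subset\fg^m$ of codimension $\sum k_i^2$. Then $Z\cap O$ is the intersection of the diagonal of $O\times O$ with
\[
\cF=\{(\si,\si')\in O\times O:\ \si_1\cdots\si_m=\si'_m\cdots\si'_1\}.
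\]
Denote the common product by $w$. The group $G^{2m}$, with one factor for each corner of the polygon, acts on $O\times O$ and preserves $\cF$.

We claim that at an irreducible $\si$ the diagonal is transversal to the orbit. Let the covector $\sum\tr\vartheta_i(d\si_i-d\si_i')$ annihilate the orbit, and put $l_i=\si_i\vartheta_i$, $r_i=\vartheta_i\si_i$. The corners give $r_i=l_{i+1}$, $l_i=r_{i+1}$, $l_1=l_m$ and $r_1=r_m$. Since $m$ is even, all $l_i$ and $r_i$ are equal to one matrix. It commutes with every $\si_i$, since $l_i\si_i=\si_ir_i$, and it is singular. So it is zero, and the covector vanishes on $O\times O$. It follows that, near irreducible points, every invariant subvariety of $O\times O$ meets the diagonal in the expected codimension.

Let $K_i$ be the corank of $\si_1\cdots\si_i$, and put $K=K_m$, $p_i=K_i-K_{i-1}$. The image of $\si_i$ meets $\ker(\si_1\cdots\si_{i-1})$ in dimension $K_i-k_i$, which is a condition of codimension $(K_i-k_i)p_i$. We have
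\[
2\sum(K_i-k_i)p_i=K^2-\sum k_i^2+\sum(k_i-p_i)^2 .
\]
The same holds for $\si'$, with numbers $p_i'$. The two product maps are equivariant fibrations over the matrices of corank $K$, so their equality has codimension $n^2-K^2$. Therefore the irreducible points of $Z$ with these invariants have codimension
\begin{equation}\label{codim}
n^2+\tfrac12\sum(k_i-p_i)^2+\tfrac12\sum(k_i-p'_i)^2
\end{equation}
in $\fg^m$. This proves (i).

\emph{Step 3: only one $\si_i$ is singular on $P$.} The set $\bar Y\setminus Y$ is cut out by one equation, so $\dim P=(m-1)n^2$. Hence a general $\si\in P$ is irreducible, and $K=\sum k_i$ by \eqref{codim}. The partial products define two flags in $\ker w$ and two flags in $\coker w$, with quotients of dimensions $k_i$ in mutually reverse orders. By acting on $\si'$ alone with the stabilizer of $w$, we see that the flags in each pair are opposite on a dense invariant open subset of this stratum of $\cF$. By transversality they are opposite at $\si$.

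For such $(\si,\si')$ consider the matrices $\xi$ with
\[
\si_{i+1}\cdots\si_m\,\xi\,\si_1\cdots\si_i=0=\si'_i\cdots\si'_1\,\xi\,\si'_m\cdots\si'_{i+1},\qquad0\le i\le m .
\]
They are the maps $\coker w\to\ker w$ that respect both flags, so they are block diagonal. The $i$-th block is arbitrary, and it corresponds bijectively to each of
\begin{align*}
\eta_i&=\si_{i+1}\cdots\si_m\,\xi\,\si_1\cdots\si_{i-1}\in\Hom(\coker\si_i,\ker\si_i),\\
\eta'_i&=\si'_{i-1}\cdots\si'_1\,\xi\,\si'_m\cdots\si'_{i+1}\in\Hom(\coker\si'_i,\ker\si'_i).
\end{align*}
At a general $\si\in P$, a limit of $w^{-1}/\|w^{-1}\|$ along $Y$ gives such a $\xi\neq0$ with $\eta_i=\eta_i'$ for all $i$. Choose $i$ and a positive rank such that $\eta_i$ has this rank on a dense subset of $P$.

Suppose that another $\si_j$ is singular. Replace $O_i$ by the $G\times G$-orbit of the pair $(\si_i,\eta_i)$, which raises its dimension by some $e$. Replace $\cF$ by the set where the flags are opposite and $\eta_i,\eta_i'$ come from the same block, which raises its dimension by $e$ as well. So the expected dimension of the intersection with the diagonal is still $(m-1)n^2$. Transversality persists: now $l_i=\si_i\vartheta_i-\vartheta'\eta_i$ and $r_i=\vartheta_i\si_i-\eta_i\vartheta'$ for some $\vartheta'$, so again $l_i\si_i=\si_ir_i$, and $l_j$ is singular. But the intersection covers a dense subset of $P$ with fibers of positive dimension, since $\eta_i$ can be rescaled. This is a contradiction.

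\emph{Step 4: eigenvalues.} We may assume $n>1$. The surface cut along $\gamma_i$ has genus $g-1$ and two boundary circles. Change the free generators $\si_j$, $j\ne i$, and multiply $\si_i$ by words in them, to obtain the standard equation $\mu b\,s=s\,b$. Here $\mu$ is the product of $g-1$ commutators of a tuple $u\in G^{m-2}$, and $b$ is conjugate to $b_i$.

A non-scalar centralizer of $u$ contains a nontrivial idempotent or nilpotent. These form finitely many conjugacy classes, each of dimension $\ge2(n-1)$, so such $u$ have codimension $\ge2(m-3)(n-1)$. Let $z,z'$ be the dimensions of the centralizers of $b$ and $\mu b$. The solutions $s$ form a space of dimension $\le(z+z')/2$, and the matrices with a given $z$ form a set of dimension $\le n^2+n-z$. So for fixed $\mu$ the pairs $(b,s)$ have dimension $\le n^2+n$. Since $n<2(m-3)(n-1)$, at a general point of $P$ the tuple $u$ has scalar centralizer. There the map $u\mapsto\mu\in\mathrm{SL}(n,\CC)$ is a submersion, with fibers of dimension $(m-3)n^2+1$.

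On $P$, the matrices $b$ and $\mu b$ have the same characteristic polynomial. If their conjugacy classes are fixed, the triples $(b,\mu b,s)$ have dimension at most $2n^2-(z+z')/2\le2n^2-n$. Equality requires both matrices to be regular, hence conjugate, and then $\det s=0$ is one more condition. If $b$ has a multiple eigenvalue, the classes depend on at most $n-1$ parameters. The total dimension is then at most $(m-1)n^2-1<\dim P$.
\end{proof}

\section{Quantum monodromy}\label{monodromy}
\subsection{The KZB connection}
For $u$ near $z_i$, in the same coordinate and frame, define $H_i$ by
\[
H_i(u)=\sum_\alpha(e^\alpha)^{(i)}J_{e_\alpha}(u)=\frac{n}{z_i-u}+H_i+O(u-z_i).
\]
The KZB connection on the space of configurations is
\begin{equation}\label{kzb}
d+\hbar\sum_i\Big(H_i\,dz_i-\frac n2\,d\log t_i\Big).
\end{equation}
The next lemma is due to Bernard and Felder \cite{Be,Fe}. We check it in our normalization.

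\begin{lemma}
The connection \eqref{kzb} does not depend on coordinates and frames, and it is flat.
\end{lemma}
\begin{proof}
The form $H_i(u)du$ does not depend on the coordinate. So the change $\tilde z=\phi(z)$ adds $\frac n2d\log\phi'$ to $H_idz_i$, which is cancelled by the last term of \eqref{kzb}. Let $h$ be a change of frame and put $\xi=h^{-1}\del_wh$ at $z_i$. Besides the conjugation, $A$ changes by $-\xi$, and $e^\alpha$ is replaced in $H_i(u)$ by $e^\alpha+(u-z_i)[\xi,e^\alpha]+\cdots$. By \eqref{casimir}, $\hbar H_i$ changes by $-\hbar(k\xi+n\xi^\circ)^{(i)}=-\xi^{(i)}$, as a connection should.

Write $J_\alpha,r_\alpha$ for $J_{e_\alpha},r_{e_\alpha}$. For $i\ne j$, Lemma \ref{currents} and the relation $[J_\alpha(u),\eta^{(j)}]=[r_\alpha(u,z_j),\eta]^{(j)}$ give $[H_i(u),H_j(v)]=K_{ij}(u,v)-K_{ji}(v,u)$, where
\[
K_{ij}=\sum_\alpha(e^\alpha)^{(i)}\Big(\sum_\beta[r_\alpha(u,z_j)-r_\alpha(u,v),e^\beta]^{(j)}J_\beta(v)+(k\,\del_vr_\alpha(u,v))^{(j)}\Big).
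\]
Let $u\to z_i$ and $v\to z_j$. The polar part of $J_\beta(v)$ is $e_\beta^{(j)}/(z_j-v)$, so $K_{ij}\to\hbar^{-1}\del_{z_j}H_i$ by \eqref{casimir}. Hence $\hbar[H_i,H_j]=\del_{z_j}H_i-\del_{z_i}H_j$.
\end{proof}

\subsection{Convergent normal form}
Fix a small polydisc $U$ in a chart. Distribute the points among disjoint closed discs in $X$, each with a centered coordinate and a frame. Then \eqref{kzb} takes the form
\[
\nabla^0+\beta,\qquad\nabla^0=d-\hbar{\sum}'\Omega_{ij}\,d\log(z_i-z_j)-\frac{n\hbar}2\sum d\log t_i .
\]
Here $\Omega_{ij}=\sum(e^\alpha)^{(i)}e_\alpha^{(j)}$, and $\sum'$ is taken over the pairs $i<j$ in the same disc. Thus $\nabla^0$ is a product of ordinary KZ connections. The coefficients of $\beta=\sum\beta_idz_i$ are of first order in the $\hbar\del_a$, and are holomorphic and bounded on the product of the discs.

If $z_1$ and $z_2$ lie in the same disc and have opposite signs, let $\iota$ and $\ev$ be the coevaluation and the evaluation in these two factors. A prime will refer to the remaining points. On the diagonal $z_1=z_2$ the two factors enter $\beta$ only through the operators $\xi^{(1)}+\xi^{(2)}$. So $\beta\iota=\iota\beta'$ and $\ev\beta=\beta'\ev$ there.

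\begin{lemma}\label{normal}
There is an invertible holomorphic function $F(z)$ on the product of the discs, whose values are matrices of operators with $\|F^{\pm1}\|_c$ bounded for some $c$, such that $\nabla^0+\beta=F\,\nabla^0F^{-1}$. On $z_1=z_2$ it satisfies $F\iota=\iota F'$ and $\ev F=F'\ev$. The constant $c$ tends to zero when the discs shrink.
\end{lemma}
\begin{proof}
Let $\mathcal{E}=\sum z_i\del_{z_i}$, $b=\beta(\mathcal{E})$ and $\Omega=\sum'\Omega_{ij}$. Take $\varepsilon$ with $4\varepsilon\|\Omega\|\le1$. The equation $\mathcal{E}F-\hbar[\Omega,F]+bF=0$, $F(0)=1$, is solved by $F=\sum F_N$, where $F_0=1$ and
\[
F_N(z)=-\int_0^1s^{-\hbar\Omega}\,b(sz)F_{N-1}(sz)\,s^{\hbar\Omega}\,\frac{ds}s .
\]
We estimate as in Ovsyannikov's proof of the Cauchy--Kovalevskaya theorem. By \eqref{norms}, $\|b(z)\|_\delta\le C|z|(1+1/\delta)$ for all $\delta>0$. By induction,
\[
\|F_N(z)\|_{N\delta}\le\big(2C|z|(1+1/\delta)\big)^N/N!\,.
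\]
Taking $\delta=c/N$, we see that the series converges in the norm $\|\cdot\|_c$ for $c>2eC\sup|z|$. Solve $\mathcal{E}\tilde F-\hbar[\Omega,\tilde F]-\tilde Fb=0$ in the same way. The operators $N-\hbar\,\mathrm{ad}\,\Omega$, $N\ge1$, are invertible, so the Taylor recursions for $F\tilde F$ and $\tilde FF$ show that $\tilde F=F^{-1}$.

Omit the scalar term with the $t_i$ and write $F^{-1}(\nabla^0+\beta)F=d+\alpha$. Then $\alpha(\mathcal{E})=-\hbar\Omega$, and flatness gives $\mathrm{Lie}_{\mathcal{E}}\,\alpha=\hbar[\Omega,\alpha]$. Hence the homogeneous components of $\alpha$ of positive degree vanish, and the remaining one is the form of $\nabla^0$. Finally, $\Omega\iota=\iota(\Omega'-n)$ and $\ev\Omega=(\Omega'-n)\ev$, so the relations on the diagonal hold for every $F_N$.
\end{proof}

It follows that the horizontal sections of \eqref{kzb} with operator values continue uniquely along any path, for $\hbar$ small enough.

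\subsection{Tangle operators}
For $z_1,z_2$ as above, put $\rho=(-t_1t_2/(z_1-z_2)^2)^{n\hbar/2}$. We use the principal branch, in the region where the base has positive real part. For horizontal sections $\Psi'$ and $\Psi$, define horizontal sections $\cup\Psi'$ and $\cap\Psi$ by
\[
\cup\Psi'=\rho\,\big(\iota\Psi'+O(z_1-z_2)\big),\qquad\cap\Psi=\lim_{z_1-z_2\to0}\rho^{-1}\ev\Psi .
\]
To see that they exist and are unique, put each of the other points in its own disc. The solutions of $\nabla^0$ are then $(z_1-z_2)^{\hbar\Omega_{12}}\prod t_i^{n\hbar/2}$ times a constant, with $\Omega_{12}=-\iota\circ\ev$. For them the claim is clear when $2n|\hbar|<1$, and Lemma \ref{normal} transfers it to \eqref{kzb}. The definitions do not depend on coordinates and frames. For any distribution of points among discs, the same lemma shows that $F$ intertwines the operations $\cup,\cap$ for $\nabla^0$ and for \eqref{kzb}.

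Let $L$ be a tangle on which the height is a Morse function with distinct critical values. Represent its framing by a nowhere zero horizontal field $t$, orthogonal to $L$ at the critical points. The horizontal sections of $L$ are configurations, with upward strands counted as positive. Going upward, compose the parallel transports with $\cup$ at the minima and $\cap$ at the maxima. Call the resulting operator $W'_L$.

For $\nabla^0$, a planar strand with one maximum and one minimum gives a $G$-endomorphism of $\CC^n$ or of its dual. It is a scalar $\varkappa\in1+\hbar\oo$, the same in both cases by duality. Put $W_L=\varkappa^{-l}\,W'_L$, where $l$ is the number of maxima.

\begin{proposition}\label{functor}
The operators $W_L$ are global and define a functor $W:\bS\to\bD[\hbar^{-1}]$. The principal symbol of $W_L$ is the covariant defined by $L$.
\end{proposition}
\begin{proof}
By \eqref{glue} the construction is compatible with changes of chart, and it clearly respects composition. At $\hbar=0$ the connection \eqref{kzb} is the tensor product of the connections $\nabla_x+\sum p_a\theta^a$ and their duals. This gives the principal symbol.

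If $t$ is replaced by $t'$, then $W_L$ is multiplied by $q^{nw}$, where $2\pi w$ is the total increase of $\arg(t'/t)$ along the monotone arcs, all traversed upward. Indeed, the contribution of $|t'/t|$ is cancelled by the factors $\rho$. Since $w$ is the difference of the framings, $W_L$ depends only on the class of the framing, and the first relation in (R2) holds.

By flatness, $W_L$ is constant under isotopies through tangles of the above kind. In a generic isotopy there are finitely many other moments, when two critical values coincide or a pair of critical points appears or disappears. Near such a moment, the part of $L$ in a thin horizontal layer lies over disjoint small discs. By Lemma \ref{normal} we may compute in this layer with $\nabla^0$. Operations in different discs then commute, and a new pair of critical points contributes $\varkappa$. So $W_L$ is an isotopy invariant.

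Relations (R1) and (R3) concern upward braids in one disc, and can also be checked for $\nabla^0$. A positive crossing is $Pe^{\pi\ii\hbar P}$, where $P$ is the flip, which gives (R1). The element in (R3) is then a unit of $\oo$ times an idempotent matrix that vanishes at $\hbar=0$, so it is zero. Finally, a trivial circle gives a scalar $o\in n+\hbar\oo$. Applying (R1) to a kink on this circle we get $o^2=[n]\,o$, so $o=[n]$.
\end{proof}

\section{Twist deformations}\label{twists}
In this section $(g,n)\ne(2,2)$. We fix $i$, and write $\gamma=\gamma_i$ and $b=b_i$.

\subsection{The Hodge moduli space}
Let $M\to\CC$ be the moduli space of semistable $\lambda$-connections of rank $n$ and degree $0$. It is the good quotient by $G$ of the space $\tilde M$ of $\lambda$-connections framed at a point, which carries a universal family. Analytically $M_1=\cK$ and $\tilde M_1=Y$, while $M_0$ is the moduli space of Higgs bundles. We use the following results.
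\begin{itemize}
\item[(M1)] The spaces $M_0$ and $\tilde M_0$ are irreducible and normal, of the same dimensions as $\cK$ and $Y$. Reducible representations have codimension $\ge2$ in $Y$. The Hitchin map is proper. See \cite[\S\S6, 10, 11]{Si1}.
\item[(M2)] If $y_j\in M_1$ leaves every compact set, then along a subsequence $\lambda_jy_j$ converges to a non-nilpotent Higgs bundle, for some $\lambda_j\to0^+$. This is the compactness of Simpson's compactification \cite[\S11]{Si2}.
\item[(M3)] $M_0\setminus T^*\cN$ has codimension $\ge2$ \cite[Theorem II.6]{Fa}.
\item[(M4)] A compact subset of $M$ is the image of a compact subset of $\tilde M$, as for any good quotient \cite{Ne}.
\end{itemize}
Let $P$ be a component of $M_1\setminus\cA$ of positive dimension. By (M2), the closure of $\CC^*P$ meets $M_0$. The intersection has dimension $\dim P$ and avoids $T^*\cN$. So by (M1) and (M3), the representations not coming from $\cA$ have codimension $\ge2$ in the normal variety $Y$. Therefore \emph{the principal symbol of a global operator is a holomorphic covariant on $Y$}.

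\subsection{Weights}
Suppose that $b$ has distinct eigenvalues $y_1,\dots,y_n$. For $\tau\in(\CC^*)^n$ in its centralizer, the \emph{twist} $\si\tau\in Y$ is obtained by replacing $\si_i$ with $\si_i\tau$. A holomorphic covariant has a Laurent expansion $f(\si\tau)=\sum f^{(\nu)}(\si)\tau^\nu$. Its \emph{weights} are the $\nu\in\ZZ^n$ that occur for some $\si$ and some ordering of the eigenvalues.

For $1\le l\le n$, let $Z_l$ be the operator of a knot that winds $l$ times along $\gamma$ in a thin annulus. Stacked with vertical strands, these operators act on $\bD(V',V)$ on both sides. They commute with one another and have scalar principal symbols $\tr b^l$. So
\[
\delta T=\pm(Z_1T-TZ_1)/(q-q^{-1})
\]
again belongs to $\bD$. By (R1), $\delta$ acts on a tangle as the signed sum of the smoothings of its crossings with $\gamma$. For the proper choice of sign, it thus acts on the symbols of tangles by the vector field $\dot\si_i=\si_ib$. The same is true for all principal symbols, because $\delta$ acts on them by a first-order differential operator, and polynomial covariants realize all $1$-jets at irreducible representations.

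For a finite symmetric set $\Lambda\subset\ZZ^n$, express $\prod_{\nu\in\Lambda}(\delta-\sum\nu_ly_l)$ through $\delta$ and the first $n$ power sums of the $y_l$. Let $P_\Lambda$ be the operator obtained by replacing the power sums with left multiplications by the $Z_l$. On principal symbols, its kernel consists of the covariants with weights in $\Lambda$. We say that $T\in\bD(V',V)$ \emph{has weights in $\Lambda$} if $P_\Lambda^jT\to0$ in the $\hbar$-adic topology. This property is the same for $T$ and $\hbar T$, and it implies that the principal symbol has weights in $\Lambda$.

\begin{lemma}\label{weights}
\textup{(i)} If $S$ and $T$ have weights in $\Lambda$ and $\Lambda'$, then $ST$ has weights in $\Lambda+\Lambda'$.

\textup{(ii)} A tangle with $N_+$ positive and $N_-$ negative strands in the $i$-th band has weights in the set of $\nu^+-\nu^-$ with $\nu^\pm\in\ZZ_{\ge0}^n$ and $\sum\nu^\pm_l=N_\pm$.

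\textup{(iii)} The operator of $\Delta$ has the single weight $(1,\dots,1)$.
\end{lemma}
\begin{proof}
(i) Work modulo $\hbar^j$ with $S\otimes T$, the tensor product being over $\oo[Z_1,\dots,Z_n]$. The operators $\delta\otimes1$, $1\otimes\delta$ and the multiplications by $Z_l$ on the left and in the middle commute. The two multiplications differ by a nilpotent operator. The polynomial $P_{\Lambda+\Lambda'}$ in $\delta\otimes1+1\otimes\delta$ vanishes on the common zeros of $P_\Lambda$ in $\delta\otimes1$ and $P_{\Lambda'}$ in $1\otimes\delta$. By the Nullstellensatz, a power of it kills $S\otimes T$.

(ii) By (i) we may assume $N_++N_-\le1$. If there is no strand in the band, $\delta$ gives zero. The $\oo$-span $\mathcal{L}$ of the tangles with a single positive strand is preserved by $\delta$ and the $Z_l$. Modulo $\hbar\mathcal{L}$ crossings can be changed, and $\delta$ inserts one turn around $\gamma$. Closing $n$ strands of (R3) around $\gamma$ then gives the Cayley--Hamilton identity, which says that $P_\Lambda\mathcal{L}\subset\hbar\mathcal{L}$ for the set $\Lambda$ of basis vectors. A negative strand is treated in the same way.

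(iii) The double braiding on the simple object $\wedge^n\CC^n\otimes\CC^n$ is a scalar. So $\delta W_\Delta=cZ_1W_\Delta$ with $c\in\oo$, and the principal symbols show that $c(0)=1$.
\end{proof}

\subsection{Indicators}
For $T\in\bD(V',V)$ with symbol $\sum\hbar^jf_j$, let $h_T$ be the upper semicontinuous regularization of
\[
\sup_j\ \limsup_{R\to+\infty}R^{-1}\log^+|f_j(x,Rp)| .
\]
All the $f_j$ obey an exponential bound with the same exponent, so $h_T$ is plurisubharmonic. By Hartogs' lemma, $f_j(x,Rp)=O(e^{NR})$ locally uniformly on the set $h_T<N$, and the same holds for the derivatives of $f_j$. The formulas of \S\,\ref{operators} now show that $h_T$ is a well-defined function on $T^*\cN$, and that
\begin{equation}\label{indicator}
h_{ST}\le h_S+h_T,\qquad h_{S+T}\le\max(h_S,h_T),\qquad h_{\hbar T}=h_T .
\end{equation}
Plurisubharmonic functions on a normal space extend across analytic subsets of codimension $\ge2$ \cite{GR}. So $h_T$ extends to $M_0$ by taking upper limits. The extension is bounded on compact sets and satisfies \eqref{indicator}.

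\begin{lemma}\label{length}
Let $L$ be a tangle, and let $\phi_1,\dots,\phi_n$ be the eigenvalues of a Higgs field $\Phi$. Then
\[
h_{W_L}(E,\Phi)\le\max\Big(0,\int_L\max_l\re(-\phi_l)\Big),
\]
where the integral is taken over the oriented projection of $L$ to $X$.
\end{lemma}
\begin{proof}
The right side is continuous, so it suffices to consider points of $T^*\cN$. Fix $\epsilon>0$. By the last statement of Lemma \ref{normal}, thin layers around the critical levels contribute at most $\epsilon$ to the indicator. Between them, the coefficients $\Psi_j(x,Rp)$ of the symbol of parallel transport satisfy
\[
\dot\Psi_j=(R\,B(s)+O(1))\Psi_j+\mathcal{P}\Psi_{j-1},\qquad B=-\sum\Phi(\dot z_l)^{(l)},
\]
where $\mathcal{P}$ is a first-order operator in $x$. Let $a(s)$ be the largest real part of an eigenvalue of $B(s)$; it is the sum over the strands of the integrand above. Using norms adapted to $B(s)$ on finitely many subintervals, we bound the propagator of the homogeneous equation from $s'$ to $s$ by $C\exp\big(R\int_{s'}^s(a+\epsilon)\big)$, uniformly near the given $(x,p)$. Variation of constants and Cauchy's inequalities give the same bound for each $\Psi_j$.
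\end{proof}

\subsection{Large twists}
Let $d\zeta^2$ be a Jenkins--Strebel differential with a single cylinder $0<\re\zeta<1$, whose closed leaves $\re\zeta=\mathrm{const}$ are isotopic to $\gamma$ \cite[\S21]{St}. We may assume that $\gamma$ is such a leaf. Indeed, an ambient isotopy moves the objects along braids, and conjugation by the operators of these braids preserves weights. Let $\omega$ be the holomorphic $1$-form whose real part is cohomologous to the form $d\re\zeta$ of the cylinder.

Put $c=(1,0,\dots,0,-1)$, or $c=0$ if $n=1$. Let $\cH_\pm\subset M_0$ be the Hitchin fiber with eigenvalues $c_l\,d\zeta\pm\omega$, and put $\cH=\cH_+\cup\cH_-$. The real parts of these eigenvalues restrict on $\gamma$ to the exact form $\pm\re\omega$. The knots defining the $Z_l$ can be taken $C^1$-close to multiples of $\gamma$, so Lemma \ref{length} gives
\begin{equation}\label{zero}
h_{Z_l}=0\quad\text{on }\cH .
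\end{equation}

Call $\si\in Y$ \emph{general} if the following conditions hold. The matrix $b$ has distinct eigenvalues. The $\si_j$ with $j\ne i$ generate the algebra $\fg$. Across each edge of the critical graph, the transition matrix between the eigenbases of holonomy in the two adjacent cylinders has no zero entries, and neither has its inverse. These conditions define a dense open subset of $Y$. For the last one, it suffices to test the $(n-1)$-th symmetric power of a Fuchsian representation, since the two holonomies are then hyperbolic elements with disjoint axes.

\begin{lemma}\label{limit}
Let $\si$ be general, with any ordering of the eigenvalues, and put $\si_{R,\tau}=\si\,\tau e^{-R(c\pm1)}$, where $\tau\in\mathrm{U}(1)^n$. As $R\to+\infty$, the points $R^{-1}\si_{R,\tau}$ of $M$ approach $\cH_\pm$, uniformly in $\tau$.
\end{lemma}
\begin{proof}
Let $\nabla$ be the flat connection of $\si$, and fix a Hermitian metric $h$ in its bundle. On the cylinder, oriented as the band, $c$ is a parallel endomorphism. The representation $\si_{R,\tau}$ is the monodromy of $\nabla_R=\nabla+R(c\,d\re\zeta\pm\re\omega)$, plus a bounded diagonal term inside the cylinder that accounts for $\tau$.

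Near every point other than the zeros of $d\zeta^2$ there are frames $F$, with $F^{\pm1}$ bounded in the metric $h$ uniformly in $R$ and $\tau$, such that
\begin{equation}\label{model}
\nabla_RF=R\,F\,\Theta,\qquad\Theta=c_0\,d\zeta\pm\omega .
\end{equation}
Here $c_0$ is a constant matrix conjugate to $c$. This is clear inside the cylinder. At a point of an edge, choose $\zeta$ so that the edge is given by $s=\re\zeta=0$. Since $-c$ is conjugate to $c$, the form $c\,d\re\zeta$ equals $c_+ds$ for $s>0$ and $c_-ds$ for $s<0$, with $c_\pm$ conjugate to $c$. As $\si$ is general, the descending filtration by the eigenvalues of $c_+$ is opposite to the ascending one for $c_-$. Let $c_0$ split both. Then $e^{-Rsc_\pm}e^{R\zeta c_0}$ and its inverse are bounded for $\pm s\ge0$. Multiplying by a unitary scalar for $\omega$, we get $F$.

Take any sequence $R_j\to\infty$ and $\tau_j$. By (M2) and (M4), we may pass to a subsequence with the following property. There are $\lambda_j\to0^+$ and Hermitian metrics $h_j$, with Chern connections $D_j$ of bounded curvature, such that $\lambda_j\nabla_{R_j}=\lambda_jD_j+\Phi_j$, where $\Phi_j$ converges uniformly, under isometric identifications, to a non-nilpotent Higgs field $\Phi$. The monodromy is $O(e^{C/\lambda_j})$, while the determinant along the $i$-th band has size $e^{\mp nR_j}$. So we may assume that $\lambda_jR_j\to a<\infty$.

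Fix $l\le n$. Let $u_j$ be $\lambda_j$ times the logarithm of the squared norm of $\wedge^l\mathrm{id}$ from $h$ to $h_j$. These functions on $X$ are uniformly Lipschitz, so after subtracting constants we may assume that they converge uniformly. Locally, $u_j$ differs by $O(\lambda_j)$ from $v_j=\lambda_j\log|s|^2$, where $s=\wedge^lF$ is holomorphic and the norm is that of $h_j$. The curvature formula gives
\begin{equation}\label{bochner}
\lambda_j\,\del_z\del_{\bar z}v_j=\frac{|\lambda_jD_js|^2}{|s|^2}-|\del_zv_j|^2+O(\lambda_j^2)\ge-C\lambda_j^2 .
\end{equation}
So the limit is continuous on $X$ and subharmonic outside a finite set. Hence it is constant, and we normalize the constants so that $v_j\to0$. The lower bound in \eqref{bochner} and integration against a cutoff function give $\del_z\del_{\bar z}v_j\to0$ in $L^1_{\mathrm{loc}}$, and then $\del_zv_j\to0$ in $L^2_{\mathrm{loc}}$. By \eqref{bochner}, along a subsequence, $|\lambda_jD_js|/|s|\to0$ almost everywhere, for all $l$.

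At such a point choose orthonormal bases in which $F$ is diagonal, with entries $\varsigma_1\ge\dots\ge\varsigma_n>0$, and put $N=\lambda_jD_jF$. For $\alpha\ne\beta$ take $l=\min(\alpha,\beta)$. The entry of $\lambda_jD_js$ with index sets $\{1,\dots,l-1,\alpha\}$ and $\{1,\dots,l-1,\beta\}$ is $\varsigma_1\cdots\varsigma_{l-1}N_{\alpha\beta}$. For any $l$, the first diagonal entry is $\varsigma_1\cdots\varsigma_l\sum_{\alpha\le l}N_{\alpha\alpha}/\varsigma_\alpha$. Hence $N_{\alpha\beta}=o(\max(\varsigma_\alpha,\varsigma_\beta))$ for all $\alpha,\beta$, that is, $N=o(1)F+F\,o(1)$. By \eqref{model},
\[
(\Phi+o(1))\,F=F\,(a\Theta+o(1)).
\]
So $\Phi$ and $a\Theta$ have the same characteristic polynomial. In particular $a>0$, and $R_j^{-1}\si_{R_j,\tau_j}$ converges to a point of $\cH_\pm$.
\end{proof}

\begin{proposition}\label{finite}
Every $T\in\bD(V',V)$ has weights in a finite set.
\end{proposition}
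\begin{proof}
Choose $N$ with $h_T<N$ on the compact set $\cH$, and let $\mathcal{L}$ consist of all $S\in\bD(V',V)$ with $h_S<N$ on $\cH$. By \eqref{indicator} and \eqref{zero}, $\mathcal{L}$ is preserved by the $Z_l$ and by $\delta$, and $\mathcal{L}\cap\hbar\bD=\hbar\mathcal{L}$. It suffices to show that the principal symbols $f$ of all $S\in\mathcal{L}$ have weights in one finite set $\Lambda$. Indeed, then $P_\Lambda\mathcal{L}\subset\hbar\mathcal{L}$.

By (M4) choose a compact set $\mathcal{C}\subset\tilde M$ that covers a neighborhood of $\cH$. Let $\si$ be general, and take any sequence $R_j\to\infty$ and $\tau_j$. By Lemma \ref{limit}, along a subsequence the points $R_j^{-1}\si_{R_j,\tau_j}$ lift to $y_j\in\mathcal{C}$ that converge to a point $y$ over $\cH$. The section $\hat f(y')=f(\lambda^{-1}y')$ is holomorphic on $\tilde M\setminus\tilde M_0$. Over a chart the $\lambda$-connections are $\lambda\nabla_x+\sum p_a\theta^a$, and $\hat f=f(x,p/\lambda)$. So $\hat f=O(e^{N/\lambda})$ for $\lambda>0$, near every point over $T^*\cN\cap\{h_S<N\}$.

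The point $y$ need not lie over $T^*\cN$. Choose a local holomorphic map $\psi$ from $\tilde M$ to $\CC^{\dim Y-1}$ whose zero set in $\tilde M_0$ is a curve through $y$ that lies over $T^*\cN$ away from $y$. In a small ball around $y$, the component through $y_j$ of the analytic set $\{\psi=\psi(y_j),\ \lambda=1/R_j\}$ has positive dimension. Its boundary tends to the boundary of that curve. By the maximum principle, $\hat f(y_j)=O(e^{NR_j})$.

This bound refers to the frame of $y_j$. In that frame, parallel transport along a fixed path is $O(e^{CR_j})$, with $C$ depending only on $\mathcal{C}$ and the path. The words of length $\le n^2$ in the untwisted generators span $\fg$. So the conjugation that relates this frame to the one in which the representation is $\si_{R_j,\tau_j}$ has norm $O(e^{C'R_j})$, where $C'$ depends only on $\mathcal{C}$. Since the sequence was arbitrary,
\[
\limsup_{R\to\infty}R^{-1}\log\max_\tau|f(\si_{R,\tau})|\le N',
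\]
with $N'$ independent of $f$ and $\si$. By Cauchy's inequalities, every weight $\nu$ of $f$ and all its permutations satisfy $-\langle\nu,c\pm1\rangle\le N'$, for both signs. These inequalities bound $|\nu_l-\nu_{l'}|$ and $|\sum\nu_l|$, so they define a finite set.
\end{proof}

\section{The quantum Riemann--Hilbert isomorphism}\label{final}
\subsection{The main theorem}
\begin{theorem}\label{main}
If $(g,n)\ne(2,2)$, then $W:\bS(V',V)\to\bD(V',V)[\hbar^{-1}]$ is bijective for all objects $V,V'$. In particular,
\[
W:\Sk_n(X)\xrightarrow{\ \sim\ }\Gamma(\cN,\cD)[\hbar^{-1}].
\]
If $(g,n)=(2,2)$, the last map is not surjective.
\end{theorem}
\begin{proof}
Let $(g,n)\neq(2,2)$, and let $Y^\nu$ be the normalization of $\bar Y$. Consider the graded algebras
\[
\CC[Z]\twoheadrightarrow\CC[\bar Y]\hookrightarrow\CC[Y^\nu],
\]
where $Z$ has the scheme structure given by its equations. Let $Q'$ be the kernel of the first map and $Q''$ the cokernel of the second. They are finitely generated graded modules supported on $Z\setminus Y$. Let a subscript $N$ denote the part of degree $\le N$ in each $\si_i$. By Proposition \ref{boundary}(i),
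\begin{equation}\label{small}
\dim Q'_N+\dim Q''_N=O(N^{\dim Y-1}).
\end{equation}

For simple $V,V'$ write $[Q]=\dim(Q\otimes\Hom(V',V))^G$. Let $\bS^+_N\subset\bS(V',V)$ be spanned by the tangles with at most $N$ strands in each band, all positive. Let $\bD_N^+$ be the $\KK$-span of the operators whose weights along each $\gamma_i$ lie in $\{\nu\in\ZZ^n_{\ge0}:\sum\nu_l\le N\}$. By Lemma \ref{weights}, $W(\bS_N^+)\subset\bD_N^+$. We claim that
\begin{equation}\label{three}
\dim\bS_N^+\le[\CC[Z]_N],\quad\dim W(\bS_N^+)\ge[\CC[\bar Y]_N],\quad\dim\bD_N^+\le[\CC[Y^\nu]_N].
\end{equation}

For the first inequality, fix the numbers of strands in the bands. The tangles in the central disc form a finitely generated $\oo$-module, which reduces modulo $\hbar$ to the multilinear covariants. Sliding crossings along the bands gives relations in $\bS$ that reduce to symmetrization. Sliding an arc across the face of the polygon gives relations that reduce to all covariants in the ideal of $Z$. The rank of the quotient module is at most the dimension of its reduction.

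The second inequality holds because the principal symbols of these tangles give all covariants in $\CC[\bar Y]_N$.

For the third, let $f$ be the principal symbol of an element of $\bD_N^+\cap\bD$. By Proposition \ref{boundary}(ii), near a general point of a boundary divisor, $\bar Y$ is a vector bundle whose fibers $\{\si_i:b_i'\si_i=\si_ib_i\}\simeq\CC^n$ are closures of twist orbits. On these fibers $f$ is a polynomial of degree $\le N$, so $f$ is locally bounded there. Hence $f$ extends holomorphically to the normal cone $Y^\nu$. It is a finite sum of homogeneous functions, so its entries lie in $\CC[Y^\nu]_N$. Now take a subspace of $\bD_N^+$ of finite dimension $r$. Its intersection with $\bD$ embeds in $\oo^r$ by means of $r$ Taylor coefficients of symbols in $(x,p)$. So this intersection is free of rank $r$, and the principal symbols of a basis are linearly independent. This proves \eqref{three}.

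Let $\bM$ be the kernel of $W$, and let $T\in\bM$. The objects $\wedge^n\CC^n\otimes(\CC^n)^*$ and $\wedge^{n-1}\CC^n$ are isomorphic, so each factor $\Delta$ removes one negative strand from every band. Hence there are constants $C,C'$ such that multiplication by $\Delta^{CN}$ embeds $\bM_N(V',V)$ in $\bS^+_{C'N}\cap\ker W$. By \eqref{three}, $\dim\bM_N(V',V)\le[Q'_{C'N}]$. By \eqref{small} and Proposition \ref{bernstein}, $T=0$.

Let now $\bM$ be the cokernel of $W$, and let $T\in\bD$. By Proposition \ref{finite}, $T$ has finitely many weights along each $\gamma_i$. By Lemma \ref{weights}, there are $C,C'$ such that $\Delta^{CN}aTa'\in\bD^+_{C'N}$ for all tangles $a,a'$ of length $\le N$. Since $\Delta$ acts invertibly on $\bM$, the class of $T$ satisfies
\[
\dim\bM_N(V',V)\le\dim\bD^+_{C'N}/W(\bS^+_{C'N})\le[Q''_{C'N}].
\]
By \eqref{small} and Proposition \ref{bernstein}, this class is zero.

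Finally, let $(g,n)=(2,2)$. The stable bundles with trivial determinant form the complement of the Kummer quartic in $\mathbb{P}^3$ \cite{NR}, and $\cN$ maps onto a finite quotient of this affine variety. So the holomorphic functions on $\cN$, acting by multiplication, span a $\KK$-vector space of uncountable dimension. The dimension of the skein algebra is countable.
\end{proof}

In particular, for $(g,n)\ne(2,2)$ the algebra $\Gamma(\cN,\cD)[\hbar^{-1}]$ does not depend on the complex structure of $X$, and the mapping class group acts on it.

\subsection{The classical limit}
\begin{corollary}[Takhtajan \cite{Ta}]
Formula \eqref{classical} holds for all $g>1$ and $n\ge1$.
\end{corollary}
\begin{proof}
Let $f_\alpha$ be the trace of monodromy along a loop $\alpha$, and let $\alpha,\beta$ be transversal loops. Compute the commutator of the operators of two knots lying over them, using (R1) and Proposition \ref{functor}. The terms of order $\hbar$ give
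\[
\sum_a\Big(\frac{\del f_\alpha}{\del p_a}\frac{\del f_\beta}{\del x_a}-\frac{\del f_\alpha}{\del x_a}\frac{\del f_\beta}{\del p_a}\Big)=2\pi\ii\sum_{z\in\alpha\cap\beta}\epsilon_z(\alpha,\beta)\,f_{\alpha_z\beta_z},
\]
where $\epsilon_z$ is the intersection sign. The sum on the right is the Poisson bracket of $\omega_G$ \cite{Go}. The differentials of trace functions span the cotangent spaces at irreducible representations. So $\cQ^*\omega_G=2\pi\ii\sum dp_a\wedge dx_a$, and it remains to use \eqref{darboux}.
\end{proof}

\subsection{Concluding remarks}
The radius of convergence in $\hbar$ obtained here depends on the link and on a compact subset of $\cN$. Thus any finite set of skein identities holds, on a given compact set, for all sufficiently small numerical values of $\hbar$. We make no claim about large $\hbar$. Bundles of nonzero degree, parabolic bundles and other reductive groups are not treated. For other groups, Proposition \ref{boundary} would need a substitute, since it uses the embedding of $G$ in the algebra of matrices.

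\begin{thebibliography}{99}
\bibitem{AMR} \textit{J.E. Andersen}, \textit{J. Mattes} and \textit{N. Reshetikhin}, Quantization of the algebra of chord diagrams, arXiv:q-alg/9701018.
\bibitem{BN} \textit{D. Bar-Natan}, On the Vassiliev knot invariants, Topology \textbf{34} (1995), 423--472.
\bibitem{Be} \textit{D. Bernard}, On the Wess--Zumino--Witten models on Riemann surfaces, Nuclear Phys. \textbf{B309} (1988), 145--174.
\bibitem{BNR} \textit{M. Bertola}, \textit{C. Norton} and \textit{G. Ruzza}, Higgs fields, non-abelian Cauchy kernels and the Goldman symplectic structure, arXiv:2102.09520.
\bibitem{Br} \textit{J. Brundan}, Representations of the oriented skein category, arXiv:1712.08953.
\bibitem{EFW} \textit{D. Eriksson}, \textit{G. Freixas i Montplet} and \textit{R.A. Wentworth}, Complex Chern--Simons bundles in the relative setting, arXiv:2109.02033.
\bibitem{Fa} \textit{G. Faltings}, Stable $G$-bundles and projective connections, J. Algebraic Geom. \textbf{2} (1993), 507--568.
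\bibitem{Fe} \textit{G. Felder}, The KZB equations on Riemann surfaces, arXiv:hep-th/9609153.
\bibitem{FGT} \textit{E. Frenkel}, \textit{S. Gukov} and \textit{J. Teschner}, Surface operators and separation of variables, arXiv:1506.07508.
\bibitem{GT} \textit{D. Gaiotto} and \textit{J. Teschner}, Quantum analytic Langlands correspondence, arXiv:2402.00494.
\bibitem{Go} \textit{W.M. Goldman}, Invariant functions on Lie groups and Hamiltonian flows of surface group representations, Invent. Math. \textbf{85} (1986), 263--302.
\bibitem{GR} \textit{H. Grauert} and \textit{R. Remmert}, Plurisubharmonische Funktionen in komplexen R\"aumen, Math. Z. \textbf{65} (1956), 175--194.
\bibitem{GJS} \textit{S. Gunningham}, \textit{D. Jordan} and \textit{P. Safronov}, The finiteness conjecture for skein modules, Invent. Math. \textbf{232} (2023), 301--363.
\bibitem{JR} \textit{D. Jordan} and \textit{I. Romaidis}, Finiteness and holonomicity of skein modules, preprint, 2025.
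\bibitem{KNPS} \textit{L. Katzarkov}, \textit{A. Noll}, \textit{P. Pandit} and \textit{C. Simpson}, Harmonic maps to buildings and singular perturbation theory, Commun. Math. Phys. \textbf{336} (2015), 853--903.
\bibitem{Kr} \textit{I. Krichever}, Isomonodromy equations on algebraic curves, canonical transformations and Whitham equations, Moscow Math. J. \textbf{2} (2002), 717--752.
\bibitem{NR} \textit{M.S. Narasimhan} and \textit{S. Ramanan}, Moduli of vector bundles on a compact Riemann surface, Ann. of Math. \textbf{89} (1969), 14--51.
\bibitem{Ne} \textit{A. Neeman}, The topology of quotient varieties, Ann. of Math. \textbf{122} (1985), 419--459.
\bibitem{RT} \textit{N. Reshetikhin} and \textit{V. Turaev}, Ribbon graphs and their invariants derived from quantum groups, Commun. Math. Phys. \textbf{127} (1990), 1--26.
\bibitem{Si1} \textit{C. Simpson}, Moduli of representations of the fundamental group of a smooth projective variety II, Publ. Math. IH\'ES \textbf{80} (1994), 5--79.
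\bibitem{Si2} \textit{C. Simpson}, The Hodge filtration on nonabelian cohomology, Proc. Sympos. Pure Math. \textbf{62}, Part 2 (1997), 217--281.
\bibitem{St} \textit{K. Strebel}, Quadratic Differentials, Springer, Berlin, 1984.
\bibitem{Ta} \textit{L.A. Takhtajan}, Goldman form, flat connections and stable vector bundles, arXiv:2105.03745.
\bibitem{Tu} \textit{V. Turaev}, Skein quantization of Poisson algebras of loops on surfaces, Ann. Sci. \'Ecole Norm. Sup. \textbf{24} (1991), 635--704.
\bibitem{Ve} \textit{E. Verlinde}, Fusion rules and modular transformations in 2D conformal field theory, Nuclear Phys. \textbf{B300} (1988), 360--376.
\bibitem{Wo} \textit{M. Wolf}, On the existence of Jenkins--Strebel differentials using harmonic maps from surfaces to graphs, Ann. Acad. Sci. Fenn. Math. \textbf{20} (1995), 269--278.
\bibitem{Xu} \textit{X. Xu}, Quantum Stokes matrices and quantum Riemann--Hilbert--Birkhoff maps, arXiv:2606.31809.
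\end{thebibliography}
\end{document}
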